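\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmA}{Theorem}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\U{\mathcal U}
\def\p{\mathfrak p}
\def\g{\mathfrak g}
\def\Hom{\mathrm{Hom}}
\def\Mod{\mathrm{Mod}}
\def\sgn{\mathrm{sgn}}
\def\rk{\mathrm{rk}\,}
\def\rel{\mathrm{rel}}

\begin{document}

\title[Growth ordinals of hyperbolic groups]{Cantor--Bendixson rank and growth ordinals over arbitrary hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of $n$-generated limit groups over any hyperbolic group has finite Cantor--Bendixson rank. Nothing is assumed about torsion or linearity. We apply this to prove the conjecture of Fujiwara and Sela in full: the exponential growth rates of a non-elementary hyperbolic group, or of a non-elementary limit group over one, have order type $\omega^\omega$.
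\end{abstract}

\maketitle

\section{Introduction}

Equations over a hyperbolic group $\Gamma$ have an algebraic geometry, developed by Sela \cite{Se} when $\Gamma$ is torsion-free and by Weidmann and Reinfeldt \cite{WR} in general. Its irreducible varieties correspond to $\Gamma$-limit groups. Our subject is the dimension of these varieties, as measured by the Cantor--Bendixson rank of the compact space $X_n$ of $\Gamma$-limit groups marked by $n$ generators.

When $\Gamma$ is free, Louder \cite{Lo1} bounded the length of strict resolutions, and Ould Houcine \cite{OH} proved that the Cantor--Bendixson rank is finite whenever $\Gamma$ is linear. Both arguments use varieties of representations, and hyperbolic groups need not be linear \cite{Ka}. Louder singled out the extension of this finiteness to hyperbolic groups as a principal difficulty \cite[Section 2]{Lo2}.

\begin{thmA}\label{t:CB}
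For every hyperbolic group $\Gamma$ and every $n$, the space $X_n$ has finite Cantor--Bendixson rank.
\end{thmA}

Our main application is to growth. For a group $L$, let $\xi(L)$ be the set of exponential growth rates $e(L,S)$, as $S$ runs over the finite generating sets of $L$. Fujiwara and Sela \cite{FS} proved that, if $\Gamma$ is non-elementary, then $\xi(\Gamma)$ is well ordered, of type at least $\omega^\omega$. Using Louder's work, they showed that the type is exactly $\omega^\omega$ for non-abelian limit groups over free groups. They conjectured the same for all non-elementary hyperbolic groups and for all limit groups over them.

\begin{thmA}\label{t:Growth}
Let $\Gamma$ be a hyperbolic group, and let $L$ be a $\Gamma$-limit group that is not virtually abelian. Then $\xi(L)$ has order type $\omega^\omega$. So does the union of the sets $\xi(L)$ over all such $L$, provided that $\Gamma$ is non-elementary.
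\end{thmA}

In particular, this applies to $\Gamma$ itself and to its finitely generated non-elementary subgroups.

\begin{remark}
Torsion cannot be avoided by passing to a subgroup of finite index. By \cite{KW}, the recently announced hyperbolic group that is not residually finite \cite{OA} yields hyperbolic groups that are not virtually torsion-free. Torsion also changes the problem. An involution may reverse the axis of a Dehn twist, and the twist is then invisible to homomorphisms to $\Z$.
\end{remark}

Our argument shares some ingredients with the method of Groves and Wilton \cite{GW}. They replace a limit group by a finitely presented \emph{$\Gamma$-approximation}, and produce infinitely many solutions from one by twisting along a splitting. Where no twist is available, they are left with an \emph{immutable} subgroup of $\Gamma$, one with finitely many conjugacy classes of embeddings. We ask how many independent twists an $n$-generated group can support.

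To count twists we differentiate them. The derivative is a cocycle, analogous to the bending cocycles of \cite{JM}. Such cocycles acquire a von Neumann dimension in any quotient of $\Gamma$ in which the twisting element has finite order, and we use two kinds of quotient. A quotient of bounded exponent sees all twists at once, and bounds the size of a hierarchy of splittings. A long Dehn filling sees one axis but remembers any given relation, and shows that each new relation uses up a twist. The idea of counting edges with a trace goes back to Linnell \cite{Li}.

The paper is organized as follows. Section \ref{s:Limit} recalls $\Gamma$-limit groups and $\Gamma$-approximations. In Section \ref{s:Split} we construct resolutions and their twisting cocycles, and Section \ref{s:Dim} collects the facts about dimension that we need. Hierarchies are bounded in Section \ref{s:Hier}. Theorem \ref{t:CB} is proved in Section \ref{s:New} and Theorem \ref{t:Growth} in Section \ref{s:Growth}, which closes with two questions.

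\section{$\Gamma$-limit groups and $\Gamma$-approximations}\label{s:Limit}

Fix a hyperbolic group $\Gamma$ and a bound $\kappa\ge2$ on the orders of its finite subgroups, and put $m=(\kappa!)^2$.

Let $G$ be finitely generated and let $\p$ be an ultrafilter on $\Hom(G,\Gamma)$. The \emph{stable kernel} $\ker\p$ consists of the elements killed by almost every $h$. The groups $G/\ker\p$ are the \emph{$\Gamma$-limit groups}, and $\p$ \emph{discriminates} $G$ if $\ker\p=1$. A finitely generated subgroup $V$ is \emph{bounded} if almost every restriction $h|_V$ is conjugate to one fixed embedding $V\to\Gamma$. The space $X_n$ is the set of stable kernels in the free group $\mathbb F_n$, with the topology of pointwise convergence. Its $k$th derived set is written $X_n^{(k)}$.

We call a subgroup of a $\Gamma$-limit group \emph{elementary} if it is infinite and virtually abelian, and \emph{non-elementary} if it is not virtually abelian. The following facts are standard \cite{WR,An}.
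\begin{itemize}
\item Torsion subgroups have order at most $\kappa$, and elementary subgroups are finitely generated.
\item An elementary subgroup lies in a unique maximal one, $A$, which is its own normalizer. There is a homomorphism $\sgn\colon A\to\{\pm1\}$ with $gy^mg^{-1}=y^{\sgn(g)m}$ for $g,y\in A$. Its kernel $A^+$ is finite-by-(free abelian), and the elements outside $A^+$ have finite order.
\item An element has infinite order if and only if its $m$th power is non-trivial. Two such elements lie in a common elementary subgroup if and only if their $m$th powers commute.
\item If $C\le\Gamma$ is maximal elementary, then its $m$th powers form an infinite cyclic normal subgroup of index at most $2\kappa m$.
\end{itemize}

Hyperbolic groups are equationally Noetherian \cite{Se,WR}. As in \cite[Section 4]{GW}, it follows that every finitely generated group $G$ has a \emph{$\Gamma$-approximation}: a finitely presented group $\hat G$ with an epimorphism $\hat G\to G$ through which every homomorphism $\hat G\to\Gamma$ factors. This has the following standard consequences.

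\begin{lemma}\label{l:Approx}
Almost every $h$ factors through $G/\ker\p$. If $K_i\to K$ in $X_n$, then $K\le K_i$ for all large $i$. Every sequence of proper epimorphisms of $\Gamma$-limit groups terminates.
\end{lemma}

\begin{definition}
Every ultrafilter on $\Hom(\mathbb F_n,\Gamma)$ has \emph{height} $\ge0$. An ultrafilter $\p$ has height $\ge k+1$ if each set in $\p$ belongs to some ultrafilter of height $\ge k$ whose stable kernel properly contains $\ker\p$.
\end{definition}

\begin{lemma}\label{l:Height}
Every $K\in X_n^{(k)}$ is the stable kernel of an ultrafilter of height $\ge k$.
\end{lemma}
\begin{proof}
For $k\geq 1$, choose $K_i\to K$ with $K_i\in X_n^{(k-1)}$ and $K_i\ne K$. By Lemma \ref{l:Approx} we may assume that $K_i>K$. By induction $K_i=\ker\p_i$ with $\p_i$ of height $\ge k-1$. Take a limit of the $\p_i$ along a non-principal ultrafilter.
\end{proof}

By \cite[Theorem 1.1]{AMO}, $\Gamma$ embeds in an infinite hyperbolic group with property (T). Enlarging $\Gamma$ enlarges $X_n$, so \emph{until Section \ref{s:Growth} we assume that $\Gamma$ is infinite and has property (T)}. In particular, $\Gamma$ fixes a vertex whenever it acts on a tree.

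\section{Splittings and resolutions}\label{s:Split}

\subsection{Standard trees}

Consider a cocompact action without inversions of a $\Gamma$-limit group $G$ on a tree. Suppose that the vertices are invariantly labelled \emph{rigid}, \emph{surface} or \emph{axial}, so that the following hold.
\begin{enumerate}[(T1)]
\item The stabilizers of the axial vertices are pairwise distinct maximal elementary subgroups.
\item No edge joins two axial vertices, and every edge with infinite stabilizer has an axial endpoint.
\item The stabilizer of a surface vertex maps with finite kernel onto the group of a compact hyperbolic $2$-orbifold with non-empty geodesic boundary. The infinite incident edge groups are preimages of boundary subgroups.
\end{enumerate}
An infinite subgroup fixes at most one axial vertex. Hence free abelian subgroups of rank at least two are elliptic. Edge stabilizers are finitely generated, and therefore so are the vertex groups in the splitting induced on any finitely generated subgroup.

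Let $a$ be an axial vertex with stabilizer $A$. A \emph{height function} at $a$ consists of an action $g\cdot t=\sgn(g)t+\varphi(g)$ of $A$ on $\R$, together with an equivariant map $\eta$ from the edges at $a$ to $\R$. Height functions form a vector space.

Let $N_a$ be the subgroup generated by the groups $G_e\cap A^+$, for $e$ an edge at $a$. Let $A_0$ consist of the elements of $A^+$ that have a positive power in $N_a$. Every homomorphism $\varphi\colon A^+\to\R$ that kills $A_0$ comes from a height function. Indeed, $\varphi$ extends to an action of $A$, and each edge group acts through a group of order at most two, so has a fixed point.

\begin{definition}
The tree is \emph{standard} if it also satisfies the following condition.
\begin{enumerate}
\item[(T4)] Any two distinct edges with infinite stabilizers that join an axial vertex to rigid vertices are separated by some height function.
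\end{enumerate}
The rigid vertex stabilizers, and the groups $A_0$ of rank at least two, are called \emph{persistent}.
\end{definition}

We use the structure theory of \cite{WR} in the following form.

\begin{theorem}[Weidmann--Reinfeldt]\label{t:WR}
A one-ended $\Gamma$-limit group $G$ acts on a tree $T_0$ with infinite edge stabilizers and non-elementary rigid vertex stabilizers. This tree satisfies (T1)--(T3), except that it may be a single surface vertex whose orbifold has no boundary but contains an essential simple closed geodesic. There is a group $\Mod(G)$ of automorphisms, containing the inner ones, with the following properties.
\begin{enumerate}
\item Each $\alpha\in\Mod(G)$ maps each vertex stabilizer to a conjugate of itself. It restricts to a conjugation on each rigid vertex stabilizer and on each $N_a$.
\item If $\p$ discriminates $G$, there are $\alpha_h\in\Mod(G)$ such that the push-forward of $\p$ under $h\mapsto h\alpha_h$ either has non-trivial stable kernel or makes $G$ bounded.
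\end{enumerate}
\end{theorem}

Here $T_0$ is the tree of cylinders \cite{GL} of the virtually abelian JSJ decomposition. Item (1) is read off from the generators of the modular group, and (2) is the shortening argument.

The next lemma replaces the envelopes of rigid vertex groups used in \cite{Se}. It is needed because one cannot twist along a dihedral edge group.

\begin{lemma}\label{l:Standard}
Let $G$ be a one-ended $\Gamma$-limit group, and fix finitely many finite subgroups of $G$. Then $G$ has a standard tree such that a finite-index subgroup of $\Mod(G)$ acts by conjugations on each of these subgroups and on each persistent subgroup.
\end{lemma}
\begin{proof}
It suffices to show that, on each subgroup in question, the restrictions of modular automorphisms fall into finitely many conjugacy classes. For a finite subgroup this follows from Theorem \ref{t:WR}(1), because axial and surface vertex groups have finitely many conjugacy classes of finite subgroups. If $T_0$ is a single surface vertex without boundary, cut along an essential geodesic and make its lifts axial vertices. There are then no persistent subgroups, and we are done.

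In the other cases, call two edges from an axial vertex to rigid vertices \emph{level} if no height function separates them. Fold all level pairs. The result is a standard tree. Its rigid vertices are the classes $Y$ of rigid vertices of $T_0$, under the equivalence relation generated by level pairs. The groups $A_0$ are unchanged. If $\alpha$ is the identity on $N_a$, then $\alpha(y)y^{-1}$ lies in the finite torsion subgroup of $A^+$ for every $y\in A_0$. This deals with $A_0$.

Let $e$ join $a$ to a rigid vertex $x$ of $T_0$, and suppose that $\alpha\in\Mod(G)$ is the identity on $G_x$. Then $\alpha(A)=A$, and $\alpha|_{N_a}$ is conjugation by an element of $A^+$. If $e'$ joins $a$ to a rigid vertex $x'$, it follows that $\alpha|_{G_{x'}}$ is conjugation by some $g_{e'}\in A^+$. This element is unique up to the centralizer of $G_{x'}$, which is finite. For a homomorphism $\lambda\colon A^+\to\R$, put
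\[
\varphi(b)=\lambda(\alpha(b)b^{-1})\quad (b\in A),\qquad \eta(e')=\lambda(g_{e'}).
\]
We may take $g_{be'}=\alpha(b)g_{e'}b^{-1}$, so $\eta$ is equivariant. Since $\varphi$ kills $N_a$, the map $\eta$ extends to a height function. So if $e'$ is level with $e$, then $\lambda(g_{e'})=\lambda(g_e)=0$ for all $\lambda$, and $g_{e'}$ lies in the torsion subgroup of $A^+$.

By induction on distance, for each $x'$ in the class $Y$ of $x$, the element conjugating $G_{x'}$ lies in a finite set independent of $\alpha$. If $t$ stabilizes $Y$, then $\alpha(t)t^{-1}$ is such a conjugating element for $tx$. Hence $\alpha(t)$ lies in a finite set. The stabilizer of $Y$ is finitely generated, so the lemma follows.
\end{proof}

\begin{proposition}\label{p:Resolution}
Let $\p$ discriminate $G$. There are epimorphisms of $\Gamma$-limit groups $G=G^0\to\dots\to G^\ell$, with composites $p^i\colon G\to G^i$, and standard $G^i$-trees $T^i$, with the following properties. Almost every $h$ has factorizations $h=h^ip^i_h$, where $p^i_h\colon G\to G^i$ and $h^i\colon G^i\to\Gamma$, and:
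\begin{enumerate}
\item $G^i\to G^{i+1}$ is injective on persistent subgroups;
\item if $p^j(P)$ lies in a persistent subgroup for all $j<i$, then $p^i_h|_P$ is conjugate to $p^i|_P$;
\item $h^i$ has infinite image on every axial vertex stabilizer; and
\item all vertices of $T^\ell$ are rigid, and on each vertex stabilizer $h^\ell$ is conjugate to a fixed embedding.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $G^i$ is discriminated by $\p^i$, starting with $\p^0=\p$. By \cite{Li}, $G^i$ is the fundamental group of a finite graph of groups with finite edge groups and with finite or one-ended vertex groups. If all the one-ended vertex groups are bounded, label every vertex rigid and stop.

Otherwise, refine this splitting by the trees of Lemma \ref{l:Standard}. Subdivide the edges with finite stabilizer, and label their midpoints and the finite vertex groups rigid. This gives $T^i$.

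For each one-ended vertex group choose $\alpha_h$ by Theorem \ref{t:WR}(2). Almost all $\alpha_h$ lie in one coset of the finite-index subgroup of Lemma \ref{l:Standard}. After composing with a fixed automorphism, which does not affect the conclusion of the theorem, they act by conjugations on persistent subgroups and on incident finite edge groups. They therefore combine into an automorphism $\alpha_h$ of $G^i$ that is a conjugation on every persistent subgroup.

Let $G^{i+1}$ be the quotient by the stable kernel of the push-forward of $\p^i$ under $h\mapsto h\alpha_h$, with the induced ultrafilter $\p^{i+1}$. Define $h^{i+1}$ by factoring $h^i\alpha_{h^i}$, using Lemma \ref{l:Approx}. Items (1)--(3) are then clear. Either $G^{i+1}$ is a proper quotient or the process stops at the next step, so it terminates by Lemma \ref{l:Approx}.
\end{proof}

We call this data a \emph{resolution}, and $i$ a \emph{level}. From now on $G$ will contain a copy of $\Gamma$. This copy fixes a vertex and is neither virtually abelian nor virtually free. By induction, it lies in a rigid vertex stabilizer at every level.

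\subsection{Twisting cocycles}

Let $\g=\bigoplus_C\mathrm{Ind}_C^\Gamma(\sgn)$, a real vector space, where $C$ runs over the conjugacy classes of maximal elementary subgroups of $\Gamma$. It has one basis vector $\omega_C$, defined up to sign, for each maximal elementary subgroup. We think of $\omega_C$ as an oriented axis.

Fix $h$ as in Proposition \ref{p:Resolution} and a level $i$. For one axial vertex $a$ in each orbit, choose a height function $\eta$, and let $\omega_a=\omega_C$ where $h^i(G^i_a)\le C$. To a pair of edges $e,e'$ at $a$ assign the \emph{jump} $(\eta(e')-\eta(e))\omega_a$. The two signs cancel under $G^i_a$, so jumps extend equivariantly to all axial vertices.

For non-axial vertices $x,x'$, let $\Delta(x,x')$ be the sum of the jumps along the geodesic from $x$ to $x'$. Then $\Delta$ is equivariant, and $\Delta(x,x')+\Delta(x',x'')=\Delta(x,x'')$. Fix a rigid vertex $x_0$, and define the \emph{twisting cocycle}
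\[
z\colon G\to\g,\qquad z(g)=\Delta(x_0,p^i_h(g)x_0).
\]
It defines an affine action $g*w=h(g)w+z(g)$. The points $w_x=\Delta(x_0,x)$ satisfy $g*w_x=w_{p^i_h(g)x}$. In particular, $z$ is a coboundary on any subgroup that fixes a non-axial vertex. Also,
\begin{equation}\label{e:Axial}
z(b)=\varphi(b)\,\omega_a\quad\text{if $h(b)=1$ and $p_h^i(b)\in (G^i_a)^+$},
\end{equation}
where we write $\varphi(b)$ for $\varphi(p^i_h(b))$.

A free abelian subgroup $B\le G$ has a \emph{filtration} $B=B^0\ge B^1\ge\cdots$, defined as follows. Suppose that $B^i$ has rank at least two. Then $p^i$ is injective on it, and $p^i(B^i)$ fixes a rigid or an axial vertex. In the first case put $B^{i+1}=B^i$. In the second, let $B^{i+1}$ be the preimage of $A_0$ in $B^i$. By Proposition \ref{p:Resolution}(4) we reach a term $B^\infty$ of rank at most one, and there we stop. Every homomorphism $B^i/B^{i+1}\to\R$ occurs as $\varphi$ in \eqref{e:Axial}.

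\section{Counting cocycles}\label{s:Dim}

For a countable group $Q$, let $\U=\U(Q)$ be the algebra of operators affiliated to its von Neumann algebra, and let $\tau$ be the trace. We refer to \cite[Chapters 6 and 8]{Lu} for the dimension of right $\U$-modules. It is additive, $\dim\U=1$, and non-zero submodules of $\U$ have positive dimension.

A homomorphism $G\to Q$ makes $\U$ a left $G$-module. For finitely generated $G$ put
\[
b_i(G)=\dim H^i(G;\U),\qquad r(G)=b_1(G)-b_0(G)=\dim Z^1(G;\U)-1 .
\]
Thus $r(G)<n$ if $G$ has $n$ generators. The number $b_0(G)$ is the reciprocal of the order of the image of $G$.

If $g\in Q$ has infinite order, then $1-g$ is invertible in $\U$. So an elementary group $E$ with infinite image has $H^0=H^1=0$. If a free abelian subgroup of finite index in $E$ has image of order $d$, then $b_0(E)\le1/d$ and $b_1(E)\le\rk E/d$.

\begin{lemma}\label{l:MV}
Let $P$ be the fundamental group of a finite graph of groups, with vertex groups $V$ and edge groups $E$. Choose submodules $H_V\le H^1(V;\U)$ and $H_E\le H^1(E;\U)$, compatible with restriction. Let $H_P$ be the preimage of $\bigoplus H_V$, and write $s(\cdot)=\dim H_{(\cdot)}-b_0(\cdot)$. Then
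\[
s(P)=\sum b_0(E)-\sum b_0(V)+\dim\ker\Big(\bigoplus H_V\to\bigoplus H_E\Big).
\]
In particular,
\[
\sum s(V)-\sum s(E)\le s(P)\le\sum s(V)+\sum b_0(E).
\]
If every $H_E$ vanishes, then $H_P\to\bigoplus H_V$ is onto.
\end{lemma}

This is the Mayer--Vietoris sequence. For example, it gives $r=0$ for a two-ended group whose finite subgroups inject into $Q$.

\begin{lemma}\label{l:Free}
Let $Q$ be finitely generated and virtually free, and let $y,y'\in Q$ generate a non-elementary subgroup $W$. Then some cocycle $Q\to\U(Q)$ is not a coboundary on $W$.
\end{lemma}
\begin{proof}
A proper cocompact action on a tree gives a cocycle $z\colon Q\to(\mathbb CQ)^k$ whose $\ell^2$-norm is unbounded on $W$. Suppose that $z(g)=(g-1)w$ on $W$, with $w\in\U^k$. Since $W$ is non-amenable, the operator $(y-1)^*(y-1)+(y'-1)^*(y'-1)$ has a bounded inverse. It sends $w$ into $(\mathbb CQ)^k$, so $w\in(\ell^2Q)^k$. Hence $z$ is bounded on $W$, a contradiction.
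\end{proof}

Now consider a quotient $\Gamma\to Q$ in which a maximal elementary subgroup $C$ has finite image $\bar C$ and torsion-free kernel. The module
\[
W_C=\{v\in\U\mid gv=\sgn(g)v\text{ for all }g\in C\}
\]
has dimension $1/|\bar C|$. Each $v\in W_C$ defines a $\Gamma$-map $\g\to\U$, written $\zeta\mapsto\zeta v$, which sends $g\omega_C$ to $gv$ and the other orbits of axes to zero. So a twisting cocycle $z$ gives cocycles $z_v$ with values in $\U$, depending linearly on $v$.

\subsection{A quotient of bounded exponent}

Ivanov and Ol'shanskii \cite{IO} proved that $\Gamma$ has infinite quotients of bounded exponent. We need the geometric form of the construction, due to Delzant and Gromov \cite{DG} for torsion-free groups and to Coulon \cite{Co} in general.

\begin{theorem}[Coulon]\label{t:Coulon}
There is a sequence of epimorphisms of hyperbolic groups $\Gamma=\Gamma_0\to\Gamma_1\to\cdots$ whose direct limit $\bar\Gamma$ has finite exponent $N$, with the following property. The kernel $K_i$ of $\Gamma_i\to\Gamma_{i+1}$ is generated by a $200\delta$-separated very rotating family on a $\delta$-hyperbolic space, whose rotation subgroups are infinite cyclic and of finite index in the stabilizers of their apices.
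\end{theorem}

In \cite{Co}, each step adjoins relations $g^N=1$ satisfying a small cancellation condition that can be made as strong as desired by increasing $N$. Such relations form a very rotating family on the cone-off, by \cite[Proposition 6.23]{DGO}.

\begin{lemma}\label{l:Burnside}
The kernel of $\Gamma\to\bar\Gamma$ is torsion-free. With coefficients in $\U(\bar\Gamma)$, every finitely generated non-elementary subgroup $V\le\Gamma$ satisfies $r(V)\ge b_0(V)$.
\end{lemma}
\begin{proof}
By \cite[Theorem 5.3]{DGO}, $K_i$ is the free product of some of the rotation subgroups, and each of its elliptic elements lies in a rotation subgroup. Apply the second statement to the subfamily formed by the $K_i$-orbits of the chosen apices. It shows that every orbit of apices is represented. So $K_i$ is free, and $\Gamma_{i+1}$ permutes a basis of $H_1(K_i)$, up to sign, with finite stabilizers. In particular, the kernel of each $\Gamma_i\to\bar\Gamma$ is torsion-free.

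There is nothing more to prove if $V$ has infinite image. Suppose that the image has order $d$, and let $V_0$ be the kernel. By Shapiro's Lemma, $r(V)=(\dim_\Q H_1(V_0;\Q)-1)/d$. So we must show that $V_0$ has first Betti number at least two.

The images $V_i\le\Gamma_i$ of $V_0$ are torsion-free and eventually trivial. Let $i$ be the last index for which $V_i$ is not cyclic. If $V_{i+1}=1$, then $V_i$ is free and we are done. Otherwise $V_i=J\rtimes\langle g\rangle$, where $J=V_i\cap K_i\ne1$.

Choose $k$ with $J\le\gamma_kK_i$ and $J\not\le\gamma_{k+1}K_i$. This gives a non-zero $g$-equivariant map
\[
H_1(J)\to\gamma_kK_i/\gamma_{k+1}K_i\hookrightarrow H_1(K_i)^{\otimes k}.
\]
The target is a free $\Z[g^{\pm1}]$-module. Hence the finitely generated $\Q[g^{\pm1}]$-module $H_1(J;\Q)$ has positive rank, and so has non-zero coinvariants. Therefore $V_i$, and with it $V_0$, has first Betti number at least two.
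\end{proof}

Put $\epsilon=1/(2\kappa N)$. With coefficients in $\U(\bar\Gamma)$, we have $\dim W_C\ge\epsilon$ and $b_0(C)\ge\epsilon$ for every $C$.

\subsection{Long Dehn fillings}

Fix a maximal elementary subgroup $C\le\Gamma$, and let $c$ generate its group of $m$th powers. For a prime $q$, put $\Gamma_{C,q}=\Gamma/\langle\!\langle c^q\rangle\!\rangle$.

The group $\Gamma$ is hyperbolic relative to any finite family of pairwise non-conjugate maximal elementary subgroups. So \cite[Theorem 1.1]{Os} gives the following for all large $q$. The group $\bar C=C/\langle c^q\rangle$ embeds in $\Gamma_{C,q}$. So does any prescribed finite subset of $\Gamma$, and so do finitely many prescribed maximal elementary subgroups that are not conjugate to $C$.

\begin{lemma}\label{l:Filling}
Let $\zeta\in\g$ have a non-zero component in the orbit of $\omega_C$. With coefficients in $\U(\Gamma_{C,q})$,
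\[
\dim\zeta W_C\ge\frac1{2\kappa mq}-O(q^{-2}).
\]
\end{lemma}
\begin{proof}
Write this component as $\beta\omega_C$, where $\beta=\sum\beta_jg_j$ and the cosets $g_jC$ are distinct. We have $W_C=u\U$, where $u=|\bar C|^{-1}\sum_{g\in\bar C}\sgn(g)g$.

Fix $g\notin C$. For large $q$ the commutator $[gcg^{-1},c]$ survives, so $g$ does not normalize the unique subgroup of order $q$ in $\bar C$. Hence $|\bar C\cap g^{-1}\bar Cg|\le2\kappa m$, and
\[
\|ugu\|_2^2=\tau(u\,g^{-1}ug)=O(q^{-2}).
\]
So $u\beta^*\beta u=\sigma u+Y$, where $\sigma=\sum\beta_j^2>0$ and $\|Y\|_2=O(q^{-1})$. The kernel of $\beta$ on $u\U$ is generated by a projection $u'\le u$, which satisfies $\sigma u'=-Yu'$. Thus $\tau(u')=O(q^{-2})$, whereas $\tau(u)\ge1/(2\kappa mq)$.
\end{proof}

\section{Hierarchies are small}\label{s:Hier}

Fix a resolution of $(G,\p)$, where $G$ contains $\Gamma$, and an infinite $n$-generated subgroup $L\le G$. The \emph{hierarchy} of $L$ is a finite rooted tree of finitely generated infinite subgroups, called \emph{nodes}, with root $L$.

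An elementary node has no children. Neither does a \emph{leaf}, by which we mean a non-elementary node that lies in a rigid vertex stabilizer at every level. For any other node $P$, let $i$ be the first level at which it does not lie in one. Then $P$ embeds in $G^i$, and we split it as follows.
\begin{enumerate}[(a)]
\item If $P$ fixes a surface vertex, it is virtually free. Write it as a graph of finite groups.
\item Otherwise, let $S\subseteq T^i$ be its minimal subtree. If some edge of $S$ has finite stabilizer in $P$, collapse all the edges with infinite stabilizer, and take the resulting splitting.
\item If no edge of $S$ has finite stabilizer in $P$, take the splitting given by $S$.
\end{enumerate}
The \emph{children} of $P$ are the infinite vertex groups, one from each orbit. We say that $P$ has \emph{type I} in cases (a) and (b), and \emph{type II} in case (c). The construction terminates: the children in (c) are elliptic at level $i$, and the children in (b) are either elliptic or have no finite edge stabilizers in their minimal subtrees.

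In case (c), $S$ is bipartite. Every vertex of $S$ has at least two neighbours, so the non-axial vertices have non-elementary stabilizers in $P$.

For a node of type I, put
\[
f(P)=\sum_E\frac1{|E|}-\sum_{V\text{ finite}}\frac1{|V|},
\]
and let $f(L)$ be the sum over all nodes of type I. If $P$ has no children, then $f(P)=-\chi(P)>0$. Otherwise, root a maximal subtree of the graph at an infinite vertex group, and pair each other vertex with the edge leading to the root. This shows that $f(P)>0$ and that $P$ has at most $1+\kappa f(P)$ children. In either case $f(P)$ is a positive multiple of $1/\kappa!$.

Choose a free abelian subgroup $B$ of finite index in each elementary node.

\begin{definition}
A homomorphism $L\to\Gamma$ is \emph{good} if it is the restriction of some $h$ as in Proposition \ref{p:Resolution}, and:
\begin{enumerate}
\item on each leaf it is conjugate to a fixed embedding;
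\item it is injective on the finite vertex and edge groups, on the finite subgroups of elementary nodes, and on the groups $B^\infty$; and
\item it has infinite image on the elementary nodes and infinite edge groups, and non-elementary image on the other nodes.
\end{enumerate}
\end{definition}

Almost every homomorphism is good. Indeed, (1) follows from Proposition \ref{p:Resolution}, while (2) and (3) amount to finitely many inequations.

\begin{proposition}\label{p:Small}
We have $f(L)\le n$. There is a number $D=D(\Gamma,n)$ that bounds the ranks of the elementary subgroups of $L$, and the total number of nodes and infinite edge groups in the hierarchy.
\end{proposition}
\begin{proof}
Fix a good homomorphism $\rho$, and use it to take coefficients in $\U=\U(\bar\Gamma)$.

\emph{Step 1: disjoint nodes.} For a finitely generated subgroup $P\le L$, let $H_P$ consist of the classes that vanish on $B\cap\ker\rho$ for every free abelian $B\le P$ of rank at least two. Put $r_0(P)=\dim H_P-b_0(P)$. Such subgroups $B$ are elliptic in all our splittings, so Lemma \ref{l:MV} applies.

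Cocycles pulled back from $\rho(P)$ satisfy the condition, so $r_0(P)\ge r(\rho(P))$. This is zero for an elementary node. For any other node it is at least $b_0(P)$, by Lemma \ref{l:Burnside}.

An infinite edge group $E$ has $r_0(E)\le0$. For either $E$ is two-ended, or every class in $H_E$ is pulled back from the two-ended group $\rho(E)$. Hence $r_0(P)$ is at least the sum of $r_0$ over the children of $P$, plus $f(P)$ if $P$ has type I. Since $r_0(L)<n$, we obtain $f(L)\le n$, and
\begin{equation}\label{e:Anti}
\sum b_0(V)\le n
\end{equation}
for any family of non-elementary nodes $V$, none of which descends from another.

\emph{Step 2: ranks.} Let $B\le L$ be free abelian, and put $J^i=B^i\cap\ker\rho$. By \eqref{e:Axial}, the restrictions to $J^i$ of the cocycles $z_v$ span a submodule of $\Hom(J^i/J^{i+1},\U)$ of dimension at least $\epsilon\,\rk(J^i/J^{i+1})$. Summing over $i$ gives
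\[
n\ge\dim Z^1(L;\U)\ge\epsilon(\rk B-2).
\]

\emph{Step 3: depth.} Let $P_0\ge P_1\ge\cdots$ be a branch of non-elementary nodes. Let $I_t$ be the kernel of the restriction $H^1(L;\U)\to H^1(P_t;\U)$. Both $I_t$ and $b_0(P_t)$ increase with $t$.

At most $n\kappa!$ of the $P_t$ have type I. At most $n\kappa!$ have type II and contain a surface vertex in $S$, because such a vertex gives a child of type I.

Consider any other $P=P_t$ that has a successor. Then $V=P_{t+1}$ is the stabilizer of a rigid vertex $x\in S$. Choose a rigid vertex $x'\in S$ at distance two from $x$, with stabilizer $V'$. By (T4), some twisting cocycle has $w_{x'}-w_x=\lambda\omega_C$ with $\lambda\ne0$. (By Proposition \ref{p:Resolution}(2), replacing $p^i$ by $p^i_\rho$ only translates $S$.) For $v\in W_C$, the class of $z_v$ lies in $I_{t+1}$.

Let $W'\le W_C$ consist of those $v$ for which this class lies in $I_t$. The pairs $(v,w)$, where $w$ is fixed by $P$ in the affine action defined by $z_v$, form a module of dimension $\dim W'+b_0(P)$. The map
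\[
(v,w)\mapsto(w-w_xv,\ w-w_{x'}v)\in\U^V\times\U^{V'}
\]
is injective, since the two coordinates differ by $\lambda v$. If $x'\in Px$, then the first coordinate determines the second. Therefore
\[
\dim I_{t+1}-\dim I_t\ge\epsilon-\big(b_0(P_{t+1})-b_0(P_t)\big)-b_0(V'),
\]
where the last term is omitted if $x'\in Px$. When it is present, $V'$ is conjugate to a child off the branch. Summing and using \eqref{e:Anti}, we see that there are at most $(2n+1)/\epsilon$ such nodes. So the depth is bounded.

\emph{Step 4: width.} We bound the number of children and infinite edge groups of a node $P$ in terms of $r(P)$. This suffices. Indeed, all children have $r\ge r_0\ge0$, so by Lemma \ref{l:MV} each has $r$ at most $r(P)+\sum\rk E$, the sum being over the infinite edge groups. We can then induct on depth, starting from $r(L)<n$.

Nodes of type I have been dealt with, so let $P$ have type II. Apply Lemma \ref{l:MV} with $H_V=0$ at non-axial vertices, and with all of $H^1$ elsewhere. With \eqref{e:Anti}, this gives $\sum_a\gamma_a\le r(P)+n$. Here $a$ runs over the axial vertices of $P\backslash S$, and
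\[
\gamma_a=\sum_{e}b_0(P_e)-b_0(P_a)+\dim\ker\Big(H^1(P_a;\U)\to\bigoplus_eH^1(P_e;\U)\Big),
\]
with $e$ running over the edges of $P\backslash S$ at $a$. If $a$ has valence $d$, then $\gamma_a\ge(d-1)\epsilon$.

The number $\gamma_a$ is also the dimension of the module of maps $\eta$, from the edges of $S$ at $a$ to $\U$, that satisfy $\eta(ge)-\eta(ge')=g(\eta(e)-\eta(e'))$ for $g\in P_a$, taken modulo constants. Suppose that $d=1$ and that the edge leads to a rigid vertex. By (T4) some height function is non-constant on the edges of $S$ at $a$. Multiplying it by the vectors in $W_C$ shows that $\gamma_a\ge\epsilon$.

It remains to count the edges at a surface vertex $x$. They correspond to distinct boundary components of the compact core orbifold $O$ of $P_x$. There are at most $4-2\chi(O)\le4+2\kappa f(P_x)$ of these. As $f(L)\le n$, the total over all surface vertices is bounded.
\end{proof}

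\section{If there is a new relation}\label{s:New}

We keep the notation of Section \ref{s:Hier}. A cocycle on a node is \emph{relative} if it is a coboundary on each leaf below that node. Twisting cocycles on $L$ are relative. For given coefficients, put $s(L)=\dim Z^1_\rel(L;\U)-1$.

Given a good homomorphism $\rho$, let $\nu(C)$ be the number of elementary nodes and infinite edge groups whose image is conjugate into $C$. Summing over conjugacy classes, $\sum_C\nu(C)\le D$.

\begin{lemma}\label{l:Values}
Let $\rho$ be good.
\begin{enumerate}
\item If $\rho$ factors through a quotient $L'$ of $L$, then $s(L)=f(L)$ for coefficients in $\U(L')$.
\item For coefficients in $\U(\Gamma_{C,q})$ taken via $\rho$,
\[
|s(L)-f(L)|\le D\,\nu(C)/q+O(q^{-2}).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{l:MV} at each node, to the relative classes. In (1), the leaves have $s=-b_0=0$, and the elementary nodes and infinite edge groups have no cohomology. The finite groups contribute $f(L)$.

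In (2), the same computation holds for large $q$, with two sources of error. An elementary group counted by $\nu(C)$ has $b_0\le1/q$ and $b_1\le D/q$. The image of a leaf is either infinite or contains two distinct subgroups of order $q$, so a leaf has $b_0\le q^{-2}$.
\end{proof}

The next proposition is an infinitesimal version of the twisting argument of \cite[Section 5]{GW}.

\begin{proposition}\label{p:New}
Let $\pi\colon L\to L'$ be a proper epimorphism onto a $\Gamma$-limit group, through which some good homomorphism factors. Then one of the following holds.
\begin{enumerate}
\item Some relative cocycle $L\to\U(L')$ does not vanish on $\ker\pi$.
\item There are $u\in\ker\pi$ and a finite set $F\subseteq L'\smallsetminus\{1\}$ with the following property. If $\rho=\rho'\pi$ is good and $\rho'$ kills no element of $F$, then $z(u)\ne0$ for some twisting cocycle $z$ of $\rho$.
\end{enumerate}
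\end{proposition}
\begin{proof}
Choose a node $P$ on which $\pi$ is not injective, but on whose children it is. Then $P$ is not a leaf. Put $K=P\cap\ker\pi$. With coefficients in $\U(L')$, every edge group has $H^1=0$. So by Lemma \ref{l:MV} every relative class on $P$ extends to one on $L$, and for (1) it suffices to find a cocycle on $P$.

\emph{Suppose that $P$ is elementary.} Then $K$ is infinite, so it contains some $u\in B\smallsetminus\{1\}$. Since $\pi$ is injective on $B^\infty$, we have $u\in B^i\smallsetminus B^{i+1}$ for some $i$. Now (2) follows from \eqref{e:Axial}.

In the remaining cases $K$ acts freely on the Bass--Serre tree of $P$. The quotient by $K$ contains an embedded cycle, which lifts to a geodesic from some point to its translate by an element $k\in K$.

\emph{Suppose that $P$ has type I.} Counting the edges crossed, with signs, defines a relative cocycle with values in $\bigoplus_E\mathbb C[L'/\pi(E)]$. It is non-zero on $k$. The groups $E$ are finite, so each summand embeds in $\U(L')$, and (1) holds.

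\emph{Suppose that $P$ has type II and the cycle meets a surface vertex $x$.} Put $Q=P_x$, and identify it with $\pi(Q)$. Let $e',e''$ be the two edges of the geodesic at $x$. Their stabilizers generate a non-elementary group. By Lemma \ref{l:Free}, some cocycle $Q\to\U(Q)$ is not a coboundary on this group. Extend it to a cocycle $z\colon P\to\U(L')$ that is a coboundary on the other children. It is relative, since $Q$ has no children.

In the affine action defined by $z$, the stabilizer of each edge $e$ has a unique fixed point $w(e)$. For edges at $x$ these points lie in $\U(Q)$, and $w(e')\ne w(e'')$. At a vertex outside $Px$, all incident edges have the same fixed point. Summing along the geodesic, starting from one of its edges $e$, we get
\[
z(k)=w(ke)-w(e)=\sum_j\pi(g_j)\,\delta_j .
\]
Here the $g_jx$ are the vertices of the cycle in $Px$, and the $\delta_j\in\U(Q)$ are not all zero. The cycle is embedded, so the cosets $\pi(g_j)Q$ are distinct. Clearing denominators on the right and comparing supports in $\ell^2L'$ shows that $z(k)\ne0$. So (1) holds.

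\emph{Suppose that $P$ has type II and the cycle meets no surface vertex.} Associate to each axial vertex $a$ the maximal elementary subgroup of $L'$ containing $\pi(P_a)$. The vertices $a$ and $ka$ give the same subgroup. Choose a shortest subpath
\[
a_0,x_1,a_1,\dots,x_d,a_d
\]
of the geodesic whose two ends give the same subgroup. Then $a_0,\dots,a_{d-1}$ give distinct subgroups. Also $d\ge2$, because $\pi$ is injective on $P_{x_1}$.

For each $t$, let $y_t\ne1$ be an $m$th power that fixes an edge of this path at $a_t$. Then $u=[y_0,y_d]\in K$. Let $F$ consist of $\pi(y_d)$ and the commutators $\pi[y_t,y_{t'}]$ for $t<t'<d$.

Let $\rho$ be as in (2). By (T4), generic height functions have non-zero jumps at each of $a_1,\dots,a_{d-1}$. So $\delta=w_{x_d}-w_{x_1}$ is a non-trivial combination of distinct axes, all different from the axis $\omega_C$ of $a_0$. In the affine action, $y_0$ fixes $w_{x_1}$ and $y_d$ fixes $w_{x_d}$. Their linear parts commute, so
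\[
z(u)=(\rho(y_0)-1)(1-\rho(y_d))\,\delta .
\]
Both $\rho(y_0)$ and $\rho(y_d)$ are non-trivial elements of the infinite cyclic group of $m$th powers in $C$. This group permutes the other axes freely, and its group ring is a domain. Hence $z(u)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:CB}]
Suppose that $X_n^{(k+1)}$ is non-empty. We will bound $k$. By Lemma \ref{l:Height} there is an ultrafilter $\p_0$ of height $\ge k+1$. We construct ultrafilters $\p_j$ of height $\ge k+1-j$, for $0\le j\le k$, together with hierarchies for the groups $L_j=\mathbb F_n/\ker\p_j$ and sets $H_j\in\p_j$ of good homomorphisms. The groups $L_j$ are infinite, because $\p_j$ has positive height.

Suppose that $\p_j$ is given, and that the leaves $V_1,\dots,V_l$ of $L_{j-1}$ embed in $L_j$ as bounded subgroups. (There are none if $j=0$.) Extend almost every $h\colon L_j\to\Gamma$ to $\Gamma*L_j*\mathbb F_l$. Take the identity on $\Gamma$, and send the $t$th free generator to an element that conjugates $h|_{V_t}$ to the fixed embedding. The quotient $G$ by the stable kernel contains $L_j$ and $\Gamma$, and each $V_t$ is conjugate into $\Gamma$ in $G$.

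Use a resolution of $G$ to define the hierarchy of $L_j$. At every level, $V_t$ fixes a unique vertex, and that vertex is rigid. Descending the hierarchy, we see that $V_t$ is conjugate in $L_j$ into a leaf. Consequently, for any coefficient module of $L_j$,
\begin{equation}\label{e:Nested}
Z^1_\rel(L_j;\U)\le Z^1_\rel(L_{j-1};\U).
\end{equation}

Let $H_j\in\p_j$ be a set of good homomorphisms of $L_j$. For $j\ge1$, we require that $H_j\subseteq H_{j-1}$. If alternative (2) of Proposition \ref{p:New} holds for $L_{j-1}\to L_j$, we also require that the members of $H_j$ kill no element of $F$. Finally, for $j<k$, choose $\p_{j+1}\ni H_j$ of height $\ge k-j$ with a strictly larger stable kernel. Since $H_j\in\p_{j+1}$, the leaves of $L_j$ embed in $L_{j+1}$ as bounded subgroups. This completes the construction. Fix $\rho\in H_k$, which is good for every $L_j$.

By \eqref{e:Nested} and Lemma \ref{l:Values}(1), we have $f(L_{j+1})\le f(L_j)$. The inequality is strict if alternative (1) holds, because evaluation at a suitable element of the kernel then maps $Z^1_\rel(L_j)/Z^1_\rel(L_{j+1})$ onto a non-zero submodule of $\U$. The values of $f$ are multiples of $1/\kappa!$ in $[0,n]$. So it suffices to bound the length of an interval $[a,b]$ on which $f(L_j)$ is constant.

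For $a\le j<b$, alternative (2) holds. It provides a relation $u_j$ of $L_{j+1}$ and a twisting cocycle $z_j$ on $L_j$ with $z_j(u_j)\ne0$. Choose an orbit of axes in which $z_j(u_j)$ has a non-zero component. Let $k_C$ be the number of $j$ for which we chose the orbit of $\omega_C$.

Take coefficients in $\U(\Gamma_{C,q})$ via $\rho$. For each such $j$, the cocycles $(z_j)_v$ are relative, whereas every cocycle on $L_{j+1}$ vanishes on $u_j$. By Lemma \ref{l:Filling}, $s(L_j)-s(L_{j+1})\ge1/(2\kappa mq)-O(q^{-2})$. For the other $j$ this difference is non-negative, by \eqref{e:Nested}. Now Lemma \ref{l:Values}(2) gives
\[
\frac{k_C}{2\kappa mq}-O(q^{-2})\le s(L_a)-s(L_b)\le\frac{D(\nu_a(C)+\nu_b(C))}{q}+O(q^{-2}).
\]
Multiply by $q$, let $q\to\infty$, and sum over conjugacy classes. We obtain $b-a\le4\kappa mD^2$. Hence $k\le(n\kappa!+1)(4\kappa mD^2+1)$.
\end{proof}

\section{Growth rates}\label{s:Growth}

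\subsection{The growth ordinal}

Now let $\Gamma$ be any non-elementary hyperbolic group. We use three results about growth.
\begin{enumerate}[(G1)]
\item If marked non-elementary subgroups $(H_i,S_i)$ of $\Gamma$ converge to $(L,S)$, then $e(H_i,S_i)\to e(L,S)$ \cite[Proposition 2.3 and Section 5]{FS}.
\item There is $\theta>0$ such that $e(H,S)\ge\theta|S|$ for every non-elementary subgroup $H\le\Gamma$ and every finite generating set $S$ of $H$ \cite{AL}.
\item If a finitely generated group has infinitely many ends, then passing to the quotient by an infinite normal subgroup strictly lowers the growth rate of every finite generating set \cite{Ya}.
\end{enumerate}

The following lemma is a familiar consequence of Baumslag's Lemma.

\begin{lemma}\label{l:Retract}
Let $G$ be a non-elementary $\Gamma$-limit group, with maximal finite normal subgroup $F$. Then $G'=G*_F(F\times\langle x\rangle)$ is discriminated by retractions onto $G$. In particular, $G'$ is a $\Gamma$-limit group.
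\end{lemma}
\begin{proof}
Consider finitely many words $g_0x^{k_1}g_1\cdots x^{k_d}g_d$ with $d\ge1$, all $k_t\ne0$, and interior letters $g_t\notin F$. Each interior letter has infinite normal closure. So we can choose $h\colon G\to\Gamma$, with non-elementary image $H$, such that no interior $h(g_t)$ lies in a finite subgroup normalized by $H$.

By \cite[Section 3]{Ol}, there is $w\in G$ such that $h(w)$ has infinite order and its maximal elementary subgroup contains no interior $h(g_t)$. After passing to a power, $w$ centralizes $F$. For large $j$, the retraction $x\mapsto w^j$ followed by $h$ kills none of the words, by \cite[Lemma 2.4]{Ol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Growth}]
The non-elementary groups form a clopen subset $E_n\subseteq X_n$, in which the subgroups of $\Gamma$ are dense. By (G1), the function $e$ is continuous on $E_n$. Let $\Xi$ be the union of the sets $\xi(L)$. The bound (G2) passes to limits, so each bounded part of $\Xi$ lies in some compact set $e(E_n)$.

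By Lemma \ref{l:Approx}, every point of $E_n$ is a local maximum of $e$. So, as in \cite{FS}, compactness rules out strictly decreasing sequences, and $\Xi$ is well ordered. For a continuous map on a compact metric space, the $k$th derived set of the image lies in the image of the $k$th derived set. By Theorem \ref{t:CB}, $e(E_n)$ therefore has order type less than $\omega^k$ for some $k$. Hence $\Xi$ has order type at most $\omega^\omega$.

For the lower bound, put $L_0=L$ and $L_{j+1}=L_j'$, as in Lemma \ref{l:Retract}. Let $S$ generate $L_{j+1}$. The retractions give markings of $L_j$ that converge to $(L_{j+1},S)$. Their growth rates converge to $e(L_{j+1},S)$, and are strictly smaller by (G3). By induction, $\xi(L_j)$ lies in the $j$th derived set of the closure of $\xi(L)$. So $\xi(L)$ has order type at least $\omega^j$ for every $j$.
\end{proof}

\subsection{Questions}

For linear groups, the Cantor--Bendixson rank of $X_n$ is controlled by the dimension of a variety of representations, which is linear in $n$. The induction in Proposition \ref{p:Small} gives a much weaker bound.

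\begin{question}
For a fixed hyperbolic group, does the Cantor--Bendixson rank of $X_n$ grow linearly in $n$?
\end{question}

The algorithms of \cite{GW} decide whether a system of equations and inequations over a torsion-free hyperbolic group has finitely many conjugacy classes of solutions. One may ask for a finer answer.

\begin{question}
Is there an algorithm that computes the Cantor--Bendixson rank of the subset of $X_n$ defined by a finite system of equations and inequations?
\end{question}

\end{document}
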